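# Duality of metric entropy with exponent one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $N(D,\alpha K^\circ)\le N(K,D)\le N(D,\alpha^{-1}K^\circ)$ for every symmetric convex body $K\subset\mathbb R^n$, where $D$ is the Euclidean unit ball and $\alpha$ is universal. This replaces the exponent $2+\varepsilon$ in the Artstein–Milman–Szarek theorem by the optimal exponent $1$. Consequently, an operator from or into a Hilbert space and its adjoint have equivalent entropy numbers at the same index. We also obtain a dimension-free volumetric formula for Euclidean covering numbers, and we disprove the "Geometric Lemma" conjectured by Milman and Szarek.

## 1. Introduction

Let $N(A,B)$ be the least number of translates of $B$ that cover $A$, and let $K^\circ$ be the polar of $K$. Symmetric means symmetric about the origin. Logarithms are natural, and $c,C$ denote positive universal constants that may change from line to line.

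### Previous results

Artstein, Milman and Szarek [1] proved the Euclidean case of Pietsch's duality conjecture: there are universal $\alpha_0,\beta\ge1$ such that every symmetric convex body $K\subset\mathbb R^n$ satisfies
$$N(D,\alpha_0K^\circ)^{1/\beta}\le N(K,D)\le N(D,\alpha_0^{-1}K^\circ)^{\beta}.\tag{1}$$
They obtained $\beta=2+\varepsilon$ with $\alpha_0=\alpha_0(\varepsilon)$, which to my knowledge is the best exponent previously known. They noted that a conjecture of Milman and Szarek [8], the Geometric Lemma, would give $1+\varepsilon$.

Exponent one was known with a loss exponential in the dimension. König and Milman [5] proved that all symmetric convex bodies $A,B\subset\mathbb R^n$ satisfy
$$C^{-n}N(B^\circ,A^\circ)\le N(A,B)\le C^nN(B^\circ,A^\circ).\tag{2}$$

Later work concerned other norms. Artstein, Milman, Szarek and Tomczak-Jaegermann [2] extended (1) to K-convex spaces, with both constants depending on the K-convexity constant. E. Milman [7] treated arbitrary symmetric pairs, with losses logarithmic in the dimension. A recent preprint of OpenAI [9] shows that for arbitrary pairs no universal constants exist.

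### New results

**Theorem 1.** There is a universal constant $\alpha$ such that, for every $n$ and every symmetric convex body $K\subset\mathbb R^n$,
$$N(D,\alpha K^\circ)\le N(K,D)\le N(D,\alpha^{-1}K^\circ).$$

Long intervals in $\mathbb R$ show that no exponent below $1$ is possible. The dilation cannot be removed either. For $K=[-R,R]^2$, the hexagonal covering gives $N(K,D)\le(8/\sqrt{27}+o(1))R^2$, while comparing areas gives the larger bound $N(D,K^\circ)\ge\pi R^2/2$.

For a bounded operator $u:X\to Y$, put $\varepsilon_N(u)=\inf\{\varepsilon>0:N(uB_X,\varepsilon B_Y)\le N\}$. The usual entropy numbers are $e_k=\varepsilon_{2^{k-1}}$.

**Corollary 2.**

(a) If one of the Banach spaces $X,Y$ is a Hilbert space, then for every bounded $u:X\to Y$ and every $N\ge1$,
$$C^{-1}\varepsilon_N(u)\le\varepsilon_N(u^*)\le C\varepsilon_N(u).$$
In particular, $e_k(u)\asymp e_k(u^*)$ for all $k$.

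(b) Every convex body $K$, symmetric or not, satisfies
$$N(D,C(K-K)^\circ)\le N(K,D)\le N(D,c(K-K)^\circ).$$

For a subspace $E$, let $P_E$ be the orthogonal projection onto $E$ and let $D_E=D\cap E$. Define
$$V(K)=\max_E\frac{\operatorname{vol}_E(P_EK)}{\operatorname{vol}_E(D_E)},$$
where $E$ ranges over all subspaces and $E=\{0\}$ contributes $1$. This obvious lower bound for $N(K,D)$ is accurate up to a factor that depends only on $K\cap D$.

**Theorem 3.** Every symmetric convex body $K$ satisfies
$$V(K)\le N(K,D)\le V(K)\,N(K\cap D,\tfrac14D)^C.$$

Finally, let $w(A)=\mathbb E\sup_{x\in A}\langle x,G\rangle$, with $G$ a standard Gaussian vector. Consider polytopes satisfying, for some $k\ge1$ and $R\ge2$,
$$K=\operatorname{conv}S,\qquad S\subset RD,\qquad |S|\le2^k,\qquad N(K,D)\le2^k.\tag{3}$$
The Geometric Lemma [1, Conjecture 13] asserts that $w(K\cap D)\le C\sqrt k$. The bound used in [1], taken from [8], is $C\sqrt k\log^3R$. A second form of the conjecture, listed as open in [3], says that a polytope containing a ball of fixed radius cannot have both its number of vertices and $N(K,D)$ subexponential in the dimension. Both forms are false.

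**Theorem 4.**

(a) Under (3), $w(K\cap D)\le C\sqrt k\log R$.

(b) For arbitrarily large $R$ there are symmetric polytopes satisfying (3), with $\log k\asymp\log R$, such that $w(K\cap D)\ge c\sqrt k\log R$.

(c) For arbitrarily large $n$ there is a polytope $P\subset\mathbb R^n$ containing $\frac14D$ whose number of vertices and covering number $N(P,D)$ are both at most $\exp(Cn/\log^2n)$.

### Outline

Let $d=\log N(K\cap4D,D)$ be the local entropy of $K$. A factor $e^{Cd}$ in either covering number can be absorbed by a constant dilation (Section 2). The main step is to find a subspace of dimension $O(d)$ that accounts for all but $O(d)$ of the entropy of $K$ (Sections 3–5). We then apply (2) in this subspace and (1) to the remainder. The exponent $\beta$ thus multiplies only an error of size $O(d)$.

## 2. Covering inequalities

In Sections 2–5, $K$ is a compact symmetric convex set.

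Let $B$ be a closed symmetric convex neighbourhood of $0$, possibly unbounded. A set is *$B$-separated* if $x-y\notin B$ for all its distinct points $x,y$. Let $M(A,B)$ be the largest size of a $B$-separated subset of $A$. We use freely the standard bounds
$$N(A,B)\le M(A,B)\le N(A,B/2).$$
The following lemma is a variant of [1, Lemmas 7 and 10].

**Lemma 5.** Let $B,T$ be closed symmetric convex neighbourhoods of $0$.

(a) $N(K,T)\le N(K,B)\,N(K\cap B,T/2)$.

(b) If $T\subset B$, then $N(K,3B)\,N(K\cap B,T)\le N(K,T/4)$.

*Proof.* (a) If $y\in K\cap(x+B)$, then $K\cap(x+B)\subset y+2(K\cap B)$.

(b) Let $(x_i)\subset K$ be $3B$-separated and let $(y_j)\subset K\cap B$ be $T$-separated. If $x_i+y_j-x_{i'}-y_{j'}\in T$, then $x_i-x_{i'}\in3B$. So $i=i'$, and then $j=j'$. Thus the sums $x_i+y_j\in2K$ are $T$-separated, and $M(2K,T)\le N(K,T/4)$. ∎

Write
$$h_K(r)=\log N(K,rD),\qquad g_K(r)=\log N(D,rK^\circ),\qquad a_K(r)=\log N(K\cap4rD,rD).$$
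Replacing $K$ by $K/s$ replaces $r$ by $sr$ in all three functions. Since $a_K(r)=\log N((K/r)\cap4D,D)$, it is nonincreasing in $r$ and nondecreasing in $K$.

**Lemma 6.** For all $r>0$,
$$h_K(r)\le h_K(2r)+a_K(r/2),\tag{4}$$
$$h_K(r)+a_K(r)\le h_K(r/64),\qquad g_K(r)+a_K(r)\le g_K(r/64).\tag{5}$$

*Proof.* By scaling, take $r=1$. Inequality (4) is Lemma 5(a) with $B=2D$, $T=D$. Lemma 5(b) with $B=D/4$, $T=D/16$ gives $h_K(3/4)+a_K(1/16)\le h_K(1/64)$. This implies the first part of (5).

For the second part, let $(x_i)\subset K\cap4D$ be $D$-separated and let $(y_j)\subset D$ be $K^\circ$-separated. It suffices to show that the points $z_{ij}=x_i/8+y_j/32\in D$ are $\frac1{32}K^\circ$-separated. This is clear for two points with the same $i$. If $i\ne i'$, then $u=(x_i-x_{i'})/2$ lies in $K$ and $|u|>1/2$, so
$$\langle u,z_{ij}-z_{i'j'}\rangle\ge|u|^2/4-|u|/16>1/32.\qquad∎$$

For a subspace $E$, define the cylinder $Z_E=\{x:|P_Ex|\le1\}$. Note that $N(K,rZ_E)=N(P_EK,rD)$.

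**Lemma 7.** If $L=P_EK$ and $0<s\le t$, then
$$h_L(3s)-h_L(t)\le h_K(s/4)-h_K(2t).$$

*Proof.* The function $b(r)=\log N(K\cap rZ_E,rD)=\log N((K/r)\cap Z_E,D)$ is nonincreasing. Lemma 5(b) gives $h_L(3s)+b(s)\le h_K(s/4)$. Lemma 5(a) gives $h_K(2t)\le h_L(t)+b(t)$. Add these inequalities and use $b(t)\le b(s)$. ∎

## 3. Small covariance forces entropy growth

This section contains the key estimate.

**Proposition 8.** Let $m\ge1$ be an integer, $\tau\ge2$ and $\delta>0$. Let $X$ be a finitely supported random vector in $D$ such that
$$\sup_z\mathbb P(|X-z|\le\delta)\le e^{-2\tau},\qquad \operatorname{Cov}X\preceq\frac1{m\tau}I.$$
Then the convex hull $L$ of its support satisfies
$$\log N\Big(L,\frac{\delta}{8m}D\Big)\ge\frac{\delta^2m\tau}{256}.$$

*Proof.* We show that a sum of $m^2$ independent copies of $X$ cannot be estimated accurately from a noisy observation. A small net of $L$ would provide an accurate estimator.

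**Step 1: one copy.** Let $G$ be a standard Gaussian vector independent of $X$. Put
$$Y=\sqrt\tau X+G,\qquad f(y)=\mathbb E[X\mid Y=y],\qquad v=\mathbb E|X-f(Y)|^2.$$
Explicitly, $f(y)$ is the mean of $X$ under the tilt proportional to $\exp(\sqrt\tau\langle X,y\rangle-\tau|X|^2/2)$. Thus $f$ is smooth and bounded, with Jacobian $\nabla f(y)=\sqrt\tau\operatorname{Cov}(X\mid Y=y)$.

The law of $(X,Y)$ has density $\exp(\sqrt\tau\langle x,y\rangle-\tau|x|^2/2)$ with respect to the law of $(X,G)$. The second moment of this density is $\mathbb Ee^{\tau|X|^2}\le e^\tau$. By Cauchy–Schwarz and the independence of $X$ and $G$,
$$\mathbb P(|X-f(Y)|\le\delta)\le e^{\tau/2}\,\mathbb P(|X-f(G)|\le\delta)^{1/2}\le e^{-\tau/2}<\tfrac12.$$
Hence
$$v\ge\delta^2/2.\tag{6}$$

Define $\varphi(y)=\mathbb E[X-f(\sqrt\tau X+y)]$. Then $\mathbb E\varphi(G)=0$, and $\mathbb E|\varphi(G)|^2\le v$ by Jensen's inequality. Let $\varphi=\sum_{q\ge1}\varphi_q$ be its Hermite expansion, grouped by degree. Gaussian integration by parts gives
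$$\varphi_1(y)=(\mathbb E\nabla\varphi(G))y=-\sqrt\tau\,\Sigma y,\qquad\text{where }\Sigma=\mathbb E\operatorname{Cov}(X\mid Y).$$
We have $0\preceq\Sigma\preceq\operatorname{Cov}X$ and $\operatorname{tr}\Sigma=v$. Therefore
$$\mathbb E|\varphi_1(G)|^2=\tau\operatorname{tr}\Sigma^2\le v/m.\tag{7}$$

**Step 2: copies with correlated noise.** Put $\rho=1/m$. Take copies $X_1,\dots,X_{m^2}$ of $X$ and standard Gaussian vectors $G_0,G_1',\dots,G_{m^2}'$, all independent. For $1\le i\le m^2$, set
$$G_i=\sqrt\rho\,G_0+\sqrt{1-\rho}\,G_i',\qquad Y_i=\sqrt\tau X_i+G_i,\qquad W_i=X_i-f(Y_i).$$
For $i\ne j$, the vectors $G_i,G_j$ are $\rho$-correlated. Conditioning on them, and using Mehler's formula and (7), we get
$$\mathbb E\langle W_i,W_j\rangle=\mathbb E\langle\varphi(G_i),\varphi(G_j)\rangle=\sum_{q\ge1}\rho^q\,\mathbb E|\varphi_q(G)|^2\le\frac{\rho v}m+\rho^2v=\frac{2v}{m^2}.$$
Consequently $W=\sum_iW_i$ satisfies
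$$\mathbb E|W|^2\le3m^2v.\tag{8}$$

**Step 3: the sum is hard to estimate.** Let $S=\sum_iX_i$, $t=\rho\tau$ and $Y_0=\sqrt t\,S+G_0$. For each $i$,
$$Y_0=\sqrt\rho\,Y_i+\Big(\sqrt t\sum_{j\ne i}X_j+G_0-\sqrt\rho\,G_i\Big).$$
The jointly Gaussian vectors $G_0-\sqrt\rho\,G_i$ and $G_i$ are uncorrelated, so the term in parentheses is independent of $(X_i,Y_i)$. Since $\mathbb E[W_i\mid Y_i]=0$, it follows that $\mathbb E[W_i\mid Y_0]=0$.

Also, $\mathbb E\langle X_j,W_i\rangle$ equals $v$ if $j=i$ and $0$ otherwise. Thus every bounded measurable function $\widehat S$ of $Y_0$ satisfies
$$\mathbb E\langle S-\widehat S,W\rangle=m^2v.$$
By Cauchy–Schwarz, (8) and (6),
$$\mathbb E|S-\widehat S|^2\ge m^2v/3\ge m^2\delta^2/6.\tag{9}$$

**Step 4: least squares over a net.** This step is a standard statistical argument. Put $r=m\delta/8$ and $H=\log N(L,\frac\delta{8m}D)$. The set $m^2L$ contains $S$ and has an $r$-net $\mathcal N$ of size $e^H$. Let $\widehat S$ minimize $|Y_0-\sqrt t\,z|$ over $z\in\mathcal N$, with ties broken in a fixed order.

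Condition on $S$, choose $z_0\in\mathcal N$ with $|S-z_0|\le r$, and put
$$\zeta=\max_{z\in\mathcal N\setminus\{z_0\}}\frac{|\langle G_0,z-z_0\rangle|}{|z-z_0|},$$
an empty maximum being $0$. A standard normal variable $\gamma$ has $\mathbb Ee^{\gamma^2/4}=\sqrt2$. So $\mathbb Ee^{\zeta^2/4}\le1+(e^H-1)(\sqrt2-1)\le e^H$, and hence $\mathbb E\zeta^2\le4H$.

Comparing $\widehat S$ with $z_0$ in the minimization gives
$$t\big(|S-\widehat S|^2-r^2\big)\le2\sqrt t\,\langle G_0,\widehat S-z_0\rangle\le2\sqrt t\,\zeta\,\big(|S-\widehat S|+r\big).$$
Thus $|S-\widehat S|\le r+2\zeta/\sqrt t$. Together with (9), this yields
$$\frac{m\delta}{\sqrt6}\le\frac{m\delta}8+4\sqrt{\frac{Hm}{\tau}}.$$
Since $1/\sqrt6-1/8>1/4$, we obtain $H\ge\delta^2m\tau/256$. ∎

## 4. Finding a projection of low rank

We first show that slow growth of local entropy forces low-dimensional structure. This is in the spirit of Freiman-type inverse theorems.

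**Lemma 9.** Suppose that $k=a_K(r)>0$ and $a_K(2^{-30}r)\le2k$. Then there is a subspace $E$ with $\dim E\le2^{24}k$ such that
$$\log N\big(P_E(K\cap4rD),\tfrac r4D\big)\ge k/2.$$

*Proof.* By scaling, take $r=1$. Let $A=K\cap4D$, and choose a $D$-separated set $\mathcal S\subset A$ of size $e^k$. Note that $k\ge\log2$. If $k<8$, then $E=\operatorname{span}\mathcal S$ works.

Suppose $k\ge8$. Put $m=2^{24}$ and $\tau=k/4$, and let $X$ be uniform on $\mathcal S/4$. Let $E$ be spanned by the eigenvectors of $\operatorname{Cov}X$ with eigenvalue greater than $1/(m\tau)$. Since $\operatorname{tr}\operatorname{Cov}X\le1$, we have $\dim E\le m\tau\le 2^{24}k$.

Assume, for a contradiction, that $N(P_EA,D/4)<e^{k/2}$. The product of a ball of radius $1/4$ in $E$ and one in $E^\perp$ has diameter less than $1$, so it contains at most one point of $\mathcal S$. Hence $X'=P_{E^\perp}X$ satisfies
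$$\sup_z\mathbb P(|X'-z|\le1/16)\le e^{k/2}e^{-k}=e^{-2\tau},\qquad\operatorname{Cov}X'\preceq\frac1{m\tau}I.$$
Its support lies in $\frac14P_{E^\perp}A$. Proposition 8 with $\delta=1/16$ therefore gives
$$h_A(2^{-29})\ge2^{-16}m\tau=64k.$$
On the other hand, 29 applications of (4) give
$$h_A(2^{-29})\le h_A(1)+29\,a_K(2^{-30})\le59k.$$
This is a contradiction. ∎

Next we find one subspace that serves all scales at once.

**Proposition 10.** Let $d=a_K(1)$. There is a subspace $E$ with $\dim E\le2^{25}d$ such that
$$h_K(2)\le60d+64\,h_{P_EK}(2^{26}).$$

*Proof.* The sequence $a_j=a_K(2^j)$, $j\ge0$, is nonincreasing and eventually zero. By (4), $h_K(2)\le\sum_ja_j$. Let
$$\mathcal J=\{j\ge30:\ a_j>0,\ a_{j-30}\le2a_j\}.$$
Every $j\ge30$ outside $\mathcal J$ has $a_j\le a_{j-30}/2$. Therefore $\sum_ja_j\le30d+\sum_{j\in\mathcal J}a_j+\frac12\sum_ja_j$, and so
$$h_K(2)\le60d+2\sum_{j\in\mathcal J}a_j.\tag{10}$$

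Partition $\mathcal J$ into the classes
$$\mathcal J_i=\{j\in\mathcal J:2^{-i-1}d<a_j\le2^{-i}d\},\qquad i\ge0.$$
For each nonempty class, let $j_i$ be its largest element, and let $E_i$ be given by Lemma 9 with $r=2^{j_i}$. Put $E=\sum_iE_i$ and $L=P_EK$. Then $\dim E\le2^{24}\sum_i2^{-i}d\le2^{25}d$.

The function $b(r)=\log N(L\cap4rD,\frac r4D)$ is nonincreasing. The set $L\cap4rD$ contains $P_E(K\cap4rD)$, whose projection onto $E_i$ is $P_{E_i}(K\cap4rD)$. Hence, for $j\in\mathcal J_i$,
$$b(2^j)\ge b(2^{j_i})\ge a_{j_i}/2\ge a_j/4.$$
Lemma 5(b) gives $b(r)\le h_L(r/16)-h_L(12r)\le h_L(r/16)-h_L(16r)$. Consequently
$$\sum_{j\in\mathcal J}a_j\le4\sum_{j\ge30}\big(h_L(2^{j-4})-h_L(2^{j+4})\big)\le32\,h_L(2^{26}).$$
Substitute this in (10). ∎

## 5. The structure theorem

Proposition 10 captures a fixed proportion of the entropy. An extremal choice of subspace captures all of it, up to $O(d)$.

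**Theorem 11.** Let $d=a_K(1)$. There is a subspace $E$ such that
$$\dim E\le12d,\qquad\log N(K\cap Z_E,2D)\le Cd.$$
Moreover, $h_K(4)\le\log V(K/4)+Cd$.

*Proof.* Let $E$ attain the maximum in $V:=V(K/96)$. Such a subspace exists by compactness of the Grassmannians. Put $j=\dim E$ and $L=P_EK$. Comparing volumes gives
$$h_L(r)\ge\log V+j\log(96/r)\qquad(r>0).\tag{11}$$

Let $F$ be any subspace, of dimension $q$, and let $A=P_FK/96$. The classical formulas of Steiner and Kubota [11] give
$$\frac{\operatorname{vol}_F(A+D_F)}{\operatorname{vol}_F(D_F)}=\sum_{i=0}^q\binom qi\,\mathbb E\,\frac{\operatorname{vol}_i(P_{H_i}A)}{\operatorname{vol}_i(D_{H_i})}\le2^qV,$$
where $H_i$ is a uniformly random $i$-dimensional subspace of $F$. The left side is at least $M(A,2D)$. Thus
$$h_{P_FK}(192)\le\log V+(\dim F)\log2\qquad\text{for every }F.\tag{12}$$

*The dimension of $E$.* Use (11) and (12), then Lemma 7 with $s=8$ and $t=192$, and finally (4) eight times:
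$$j\log2\le h_L(24)-h_L(192)\le h_K(2)-h_K(384)\le h_K(2)-h_K(512)\le8d.$$
Hence $j\le12d$.

*The remainder.* Put $K'=K\cap768Z_E$. Since $a_{K'}(1)\le d$, Proposition 10 gives a subspace $E'$ with $\dim E'\le2^{25}d$ and
$$h_{K'}(2)\le60d+64\,h_{P_{E'}K'}(2^{26}).\tag{13}$$
Let $F=E+E'$, so that $Z_F\subset Z_E$. Lemma 5(b) with $B=768Z_E$ and $T=768Z_F$ gives
$$h_L(2304)+h_{P_FK'}(768)\le h_{P_FK}(192).$$
Insert (11) and (12). The terms $\log V$ cancel, leaving
$$h_{P_{E'}K'}(2^{26})\le h_{P_FK'}(768)\le(\dim F)\log2+j\log24\le Cd.$$
By (13), $h_{K'}(2)\le Cd$. Since $K\cap Z_E\subset K'$, the first assertion follows.

Finally, Lemma 5(a) with $B=768Z_E$ and $T=4D$, followed by (12), gives
$$h_K(4)\le h_L(768)+h_{K'}(2)\le\log V+Cd.$$
It remains to note that $V\le V(K/4)$. ∎

**Proof of Theorem 3.** The lower bound follows by projecting a covering and comparing volumes. The upper bound is the last assertion of Theorem 11, applied to $4K$. ∎

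## 6. Duality

**Proof of Theorem 1.** Let $d=a_K(1)$, take $E$ from Theorem 11, and put $K_0=K\cap Z_E$. Thus $h_{K_0}(2)\le Cd$.

The polar of $P_EK$ within $E$ is $K^\circ\cap E$. Let $\Lambda=\log N(D_E,K^\circ\cap E)$, computed in $E$. Since $\dim E\le12d$, inequality (2) gives
$$|\Lambda-h_{P_EK}(1)|\le Cd.\tag{14}$$

We have $\Lambda\le\log M(D,K^\circ)\le g_K(1/2)$. By Lemma 5(a) and (14),
$$h_K(4)\le h_{P_EK}(1)+h_{K_0}(2)\le g_K(1/2)+Cd.\tag{15}$$

For the other direction, apply (1), with any fixed valid pair $\alpha_0,\beta$, to $K_0/2$:
$$\log N(D,2\alpha_0K_0^\circ)\le\beta\,h_{K_0}(2)\le Cd.$$
Moreover, $K_0^\circ=\operatorname{conv}(K^\circ\cup D_E)\subset K^\circ+D_E$, so $\log N(K_0^\circ,2K^\circ)\le\Lambda$. Composing these two coverings and using (14), we obtain
$$g_K(4\alpha_0)\le\Lambda+Cd\le h_K(1)+Cd.\tag{16}$$

Fix a universal integer $p$ at least as large as the final constants in (15) and (16). For $r\le1$ we have $a_K(r)\ge d$. So $p$ applications of (5) absorb the errors:
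$$h_K(4)\le g_K(64^{-p}/2),\qquad g_K(4\alpha_0)\le h_K(64^{-p}).$$
These inequalities hold for every symmetric convex body. Applying them to dilates of $K$ proves the theorem with $\alpha=8\alpha_0\,64^p$. ∎

**Proof of Corollary 2(a).** Complex spaces may be regarded as real ones. We claim that every bounded symmetric convex subset $K$ of a Hilbert space with unit ball $D$ satisfies
$$M(K,2\alpha D)\le M(D,K^\circ),\qquad M(D,2\alpha K^\circ)\le M(K,D).\tag{17}$$
It suffices to bound the sizes of finite separated sets with at least two points.

Given such a $2\alpha D$-separated subset of $K$, let $A$ be its absolutely convex hull and $F$ its span. Take $A^\circ$ within $F$, so that $K^\circ\cap F\subset A^\circ$. By Theorem 1, the size of the set is at most
$$N(A,\alpha D_F)\le N(D_F,A^\circ)\le M(D,K^\circ).$$

Given a finite $2\alpha K^\circ$-separated set $(y_i)\subset D$, choose $x_{ij}\in K$ with $\langle x_{ij},y_i-y_j\rangle>2\alpha$ for $i\ne j$. Let $A$ be the absolutely convex hull of the $x_{ij}$, and $F$ its span. The points $P_Fy_i$ are $2\alpha A^\circ$-separated, so their number is at most
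$$N(D_F,\alpha A^\circ)\le N(A,D_F)\le M(K,D).$$
This proves (17).

If $Y$ is a Hilbert space, take $K=uB_X$; the gauge of $K^\circ$ is then $y\mapsto\|u^*y\|$. If $X$ is a Hilbert space, take $K=u^*B_{Y^*}$; the gauge of $K^\circ$ is then $x\mapsto\|ux\|$. In either case, applying (17) to all dilates of $K$ gives the assertion with $C=4\alpha$. ∎

**Proof of Corollary 2(b).** By Theorem 1, it suffices to show that
$$N(K-K,160D)\le N(K,D)\le N(K-K,D).$$
The second inequality is trivial. For the first we follow the proof of Ruzsa's triangle inequality.

Take a $4D$-separated subset of $K-K$, with a fixed representation $x-y$, $x,y\in K$, of each element. Take also a $2D$-separated set of points $z\in K$. Partition $2K$ into $N(K,D/2)$ cells of diameter at most $2$. The cells containing $x+z$ and $y+z$ determine first $x-y$ and then $z$. Hence
$$h_{K-K}(4)\le2h_K(1/2)-h_K(2).$$

Some ball of radius $2$ meets $K$ in a set $A$ with $h_A(1/2)\ge h_K(1/2)-h_K(2)$. If $(x_i)\subset K$ and $(y_j)\subset A$ are $\frac12D$-separated, then the points $(9x_i+y_j)/10\in K$ are $\frac1{20}D$-separated. Thus
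$$2h_K(1/2)-h_K(2)\le h_K(1/40).$$
Combine the two displays and rescale. ∎

## 7. The Geometric Lemma

**Proof of Theorem 4(a).** The centres of a covering of $K$ by unit balls may be projected onto $K$. So there is a $1$-net $\mathcal N$ of $K$ with $S\subset\mathcal N\subset K$ and $|\mathcal N|\le2^{k+1}$.

For $a,b\in\mathcal N$, write $(a+b)/2=y_{ab}+z_{ab}$ with $y_{ab}\in\mathcal N$ and $z_{ab}\in D$. Let $Z=\operatorname{conv}\{z_{ab}\}$. By induction on $\ell$, every average of $2^\ell$ points of $S$ lies in $\mathcal N+\ell Z$.

Take $\ell=\lceil2\log_2R\rceil$ and $x\in K\cap D$. Following Maurey's empirical method, let $\widehat x$ be the average of $2^\ell$ independent $S$-valued random vectors with mean $x$. Then $\mathbb E\widehat x=x$ and $\mathbb E|\widehat x|\le1+R2^{-\ell/2}\le2$.

Write $\widehat x=y+\ell z$ with $y\in\mathcal N$ and $z\in Z$. Then $\mathbb E|y|\le\ell+2$, and taking expectations gives
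$$x\in(\ell+2)\operatorname{conv}\big(\{0\}\cup\{y/|y|:0\ne y\in\mathcal N\}\big)+\ell Z.$$
Each of the two convex hulls is generated by at most $2^{2k+2}$ points of $D$, so each has Gaussian width at most $C\sqrt k$. ∎

**Proof of Theorem 4(b).** The example is a weighted summation operator on a forest. The covering argument adapts the "essential trees" of Lifshits [6].

Fix an integer $J\ge1$ and put $q=J4^J$. Take a forest with $4^J$ roots at level $0$, in which each vertex at level $i-1$ has $2^{J4^i}$ children, for $1\le i\le J$. Level $i$ then has at most $2^{2J4^i}$ vertices. Write $i(u)$ for the level of $u$, and let $(e_u)$ be an orthonormal basis indexed by the vertices. For each leaf $v$, put
$$x_v=\sum_{u\text{ on the path from a root to }v}2^{J-i(u)}e_u.$$
Let $Q=\operatorname{conv}\{\pm x_v\}$. There are at most $2^{2q+1}$ generating points, and $|x_v|^2\le\frac43\,4^J$.

*Covering number.* Let $x=\sum_v\lambda_vx_v$ with $\sum_v|\lambda_v|\le1$. Let $\mu(u)$ be the sum of $|\lambda_v|$ over the leaves of the subtree rooted at $u$. Then $|\langle x,e_u\rangle|\le2^{J-i(u)}\mu(u)$.

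Call $u$ *heavy* if $\mu(u)\ge4^{i(u)-J}$, and *light* otherwise. The parent of a heavy vertex is heavy. If $u$ is light, the squared coordinates of $x$ on its subtree sum to at most
$$\mu(u)^2\sum_{i\ge i(u)}4^{J-i}\le\tfrac43\,4^{J-i(u)}\mu(u)^2\le\tfrac43\,\mu(u).$$
Sum this over the light vertices that have no light parent. Their subtrees are disjoint, so the light part of $x$ has squared norm at most $4/3$.

There are at most $\sum_i4^{J-i}\le2\cdot4^J$ heavy vertices. They are determined by the set $U$ of heavy vertices with no heavy child. The subtrees rooted in $U$ are disjoint, so $\sum_{u\in U}4^{i(u)}\le4^J$. With $\theta=2^{-3J}$, the number of sets $U$ satisfying this inequality is at most
$$\theta^{-4^J}\prod_u\big(1+\theta^{4^{i(u)}}\big)\le2^{3q}\exp\Big(\sum_{i\ge0}2^{-J4^i}\Big)\le e\,2^{3q}.$$

For a fixed heavy set, the heavy part of $x$ lies in a ball of radius $2^{J+1}$ and dimension at most $2\cdot4^J$. This ball has a $\frac12$-net of size at most $(1+2^{J+3})^{2\cdot4^J}\le2^{10q}$. Therefore
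$$N(Q,2D)\le e\,2^{13q}\le2^{14q}.$$

*Width.* Given $G$, start at a root and repeatedly move to the child $u$ with the largest value of $\langle G,e_u\rangle$. Each choice involves new independent coordinates. The expected maximum of $b\ge2$ independent standard normal variables is at least $c\sqrt{\log b}$. So the resulting leaf $v$ satisfies
$$\mathbb E\langle x_v,G\rangle\ge c\sum_{i=1}^J2^{J-i}\sqrt{J4^i}=cJ\sqrt q.$$
The $4^J$ vectors obtained in this way from the different roots are orthogonal. Their average thus has squared norm at most $4/3$, and so lies in $Q\cap2D$. Hence $w(Q\cap2D)\ge cJ\sqrt q$.

Now take $K=Q/2$, regarded as a body in its span, with $k=14q$ and $R=2^J$. ∎

**Proof of Theorem 4(c).** We use V. Milman's form of Dvoretzky's theorem, stated for projections (see [4, 10]). If $A\subset D$ is a symmetric convex body and $1\le n\le c\,w(A)^2$, then there is a linear map $\Gamma$ onto $\mathbb R^n$ with $D\subset\Gamma A\subset2D$.

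Apply this to $A=K\cap D$, with $K$ from part (b) and $n=\lfloor c'k\log^2k\rfloor$ for a small universal $c'>0$. The polytope $P=\Gamma K/4$ contains $\frac14D$ and has at most $2^k$ vertices. As in Lemma 5(a), $K$ is covered by $2^k$ translates of $2A$, so $N(P,D)\le2^k$. Finally, $k\le Cn/\log^2n$. ∎

**Remark.** Proposition 8 uses the Euclidean structure essentially. The argument does not decide whether exponent one holds in all K-convex spaces, the setting of [2].
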